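\documentclass[11pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{lmodern,microtype}
\usepackage[margin=1.25in]{geometry}
\usepackage{amssymb,mathtools}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}

\newcommand{\DLA}{\textsc{dla}}
\newcommand{\UIPQ}{\textsc{uipq}}
\newcommand{\PP}{\mathbf P}
\newcommand{\EE}{\mathbf E}
\newcommand{\NN}{\mathbf N}
\newcommand{\Z}{\mathbb Z}
\newcommand{\BB}{\mathbb B}
\newcommand{\q}{\mathfrak q}
\newcommand{\e}{\mathfrak e}
\newcommand{\uu}{\mathfrak u}
\newcommand{\vv}{\mathfrak v}
\newcommand{\g}{\mathfrak g}
\newcommand{\cc}{\mathfrak c}

\title[\DLA{} on uniform random planar maps]
{Diffusion-limited aggregation on uniform random planar maps:\\
screening, sparsity, and a power-law lower bound}
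\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
We prove that external Diffusion-Limited Aggregation (\DLA{}) on the uniform
infinite planar quadrangulation has strictly smaller dimension than the
underlying lattice. Balls of radius $r$ have volume $r^{4+o(1)}$, but for some
$\alpha>0$ and all large $r$, at most $r^{4-\alpha}$ of their vertices are ever
occupied. Hence the radius of the $n$-particle aggregate exceeds the volume
bound $n^{1/4}$ by a power of $n$. The same holds on the dual lattice, the
uniform infinite $4$-regular planar map. The proof combines a Beurling-type
estimate obtained by peeling with a multiscale bound on occupation
probabilities. The corresponding statements on $\Z^d$ remain open.
\end{abstract}
\maketitle

\section{Introduction}

In the Diffusion-Limited Aggregation (\DLA{}) model of Witten and Sander
\cite{WS81}, random walkers arrive one at a time from infinity and stick to a
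growing cluster. The central prediction is that the cluster is fractal, in the
sense that its mass grows with a smaller exponent than the volume of the
surrounding space. On $\Z^d$, Dembo and Junge \cite{DJ26} recently proved that
a positive fraction of the $n$ particles lies outside any compact shape scaled
to volume $n$. They conjecture that this fraction tends to one, and they ask
whether the radius divided by $n^{1/d}$ diverges.

We prove the analogues of both statements, with a power saving, when the square
lattice is replaced by a uniformly random planar lattice of squares. The growth
rule is the usual one and the model has no parameter. We do not settle either
question on $\Z^d$, since the proof uses the fluctuations of the random lattice
at all scales.

\subsection{\DLA{} on the \UIPQ{} and its dual}

The \emph{uniform infinite planar quadrangulation} (\UIPQ{}) is the local limit
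of uniform rooted quadrangulations of the sphere \cite{CD06,Kri05}. Throughout,
$G$ is either the \UIPQ{} with root vertex $o$ (the \emph{primal case}) or its
$4$-regular dual with root face $o$ (the \emph{dual case}). Let $\BB_r$ be the
ball of radius $r$ around $o$ in $G$.

Fix a finite connected set $A$ of vertices and run simple random walk $(S_t)$
from $z\notin A$. Under the \emph{site rule}, used in \cite{DJ26}, the attached
vertex $Y$ is the first vertex of the walk that is adjacent to $A$. Under the
\emph{bond rule}, used in \cite{GP21}, it is the last vertex before the walk
enters $A$. Our results hold for both rules. Put
\begin{equation}\label{eq:harm}
 \mu_A(y)\coloneqq\lim_{z\to\infty}\PP_z(Y=y).
\end{equation}
The graph $G$ is recurrent \cite{BS01,GN13} and its uniform spanning tree has
one end \cite{EH24}, so the limit exists \cite[Theorem~14.2]{BLPS01}. Start
from the seed $A_1\coloneqq\{o\}$, obtain $A_{n+1}$ by adding to $A_n$ a vertex
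with law $\mu_{A_n}$, and set $A_\infty\coloneqq\bigcup_nA_n$.

Almost surely $|\BB_r|=r^{4+o(1)}$. See \cite{CD06,BC13} for the primal case;
the dual case follows because degrees within distance $r$ of the root are at
most polylogarithmic \cite{BC13}. Our main result says that the aggregate has a
strictly smaller exponent. The constant $\alpha$ may differ between statements.

\begin{theorem}\label{thm:mass}
There is $\alpha>0$ such that almost surely, for all large $r$,
\[
 |A_\infty\cap\BB_r|\le r^{4-\alpha}.
\]
\end{theorem}

Volume growth alone forces the radius of $A_n$ to be at least $n^{1/4-o(1)}$.
Theorem~\ref{thm:mass} improves this exponent, for nearly all particles as well
as for the farthest one.

\begin{corollary}\label{cor:radius}
There is $\alpha>0$ such that almost surely, for all large $n$, all but at most
$n^{1-\alpha}$ particles of $A_n$ lie at distance greater than $n^{1/4+\alpha}$
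from $o$.
\end{corollary}

Behind these results is a finite-volume estimate that holds for arbitrary
surroundings. A \emph{quadrangulation with half-perimeter $p$} is a rooted
planar map $\q$ whose root face has degree $2p$ and whose other faces, called
\emph{cells}, have degree four. The boundary of the root face need not be
simple, and for $p=0$ the map is a single vertex. Write $|\q|$ for the number of
cells. The \emph{Boltzmann law} $\PP^{(p)}$ gives each finite such map a
probability proportional to $12^{-|\q|}$.

In the primal case, $G(\q)$ is the graph of $\q$ and the \emph{sites} of $\q$
are its vertices not on the root face. In the dual case, $G(\q)$ is the dual
graph and the sites are the cells. Write $V(\q)$ for the set of sites, and call
the other vertices of $G(\q)$ \emph{external}. Under $\PP^{(p)}$ the mean number
of sites is of order $p^2$.

\begin{theorem}\label{thm:disk}
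There are $\alpha>0$ and $C<\infty$ with the following property. Sample $\q$
from $\PP^{(p)}$ and glue it along its boundary into any infinite planar map
whose graph (in the dual case, whose dual graph) is recurrent and admits the
limit \eqref{eq:harm}. Run \DLA{} on that graph from any seed outside $V(\q)$.
The surrounding map and the seed may depend on $\q$. Then
\[
 \EE\,|A_\infty\cap V(\q)|\le Cp^{2-\alpha}.
\]
\end{theorem}

For comparison, \cite[Theorem~1.3]{DJ26} shows that a small positive fraction of
a large cube in $\Z^d$ stays vacant forever. Here the mean fraction that is ever
filled decays like a power of the volume.

\subsection{Past results}

On $\Z^d$, Kesten's upper bounds on the radius \cite{Kes87,Kes90}, revisited in
\cite{LS23}, have no nontrivial counterpart from below. The results of
\cite{DJ26} improve the volume bound by a constant factor.

The closest earlier work is that of Gwynne and Pfeffer \cite{GP21}. On
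spanning-tree-weighted maps with volume exponent $d$, they found the exact
diameter $n^{2/d+o(1)}$, so \DLA{} is fractal there too. Their proof uses an
identity in law between the complements of \DLA{} and of loop-erased random
walk, which is closely related to the construction of quantum Loewner evolution
\cite{MS16}. They point out that this identity does not appear to hold for
uniform maps. Mithal \cite{Mit26} proved polynomially sublinear \emph{upper}
bounds on the diameter for mated-\textsc{crt} maps. To our knowledge,
Corollary~\ref{cor:radius} is the first nontrivial lower bound on uniform maps,
where zero density was also open.

Several tools are borrowed. Bounding harmonic measure by making a walk
disconnect an annulus is the classical route to Beurling estimates, and it is
used for random maps in \cite{Mit26}. We use Budd's version \cite{Bud16} of the
peeling process; see \cite{Cur23}. Peeling along a random walk is due to
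Benjamini and Curien \cite{BC13}. Branching peeling and its relation to the
infinite map appear in \cite{BBCK18}. Our only input on distances is the
roundness theorem of Curien and Marzouk \cite{CM20}.

\subsection{Further questions}

Our $\alpha$ is not explicit. A Markovian exploration of the \UIPQ{} reaches
distance $r$ in about $r^3$ steps \cite{CM20}. \DLA{} is not such an
exploration, because harmonic measure depends on the unexplored map. It is still
natural to ask whether $|A_\infty\cap\BB_r|\le r^{3+o(1)}$.

Lemma~\ref{lem:screen} below also holds on $\Z^2$. What is missing there is a
supply of large regions screened by much smaller ones. On $\Z^2$ the loss of
density would have to come from the instability of the growth itself.

\subsection{Organization}

Section~\ref{sec:ideas} describes the argument. Section~\ref{sec:disk} states
four lemmas and derives Theorem~\ref{thm:disk} from them. Three of the lemmas
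are proved in Section~\ref{sec:lemmas} and the fourth in
Section~\ref{sec:exist}. Section~\ref{sec:mass} proves Theorem~\ref{thm:mass}
and Corollary~\ref{cor:radius}.

\section{Proof Ideas}\label{sec:ideas}

Suppose that a collar $T$ surrounds a region $B$. Suppose also that, from one
starting point and with probability at least $1/K$, the walk separates $B$ from
the outside twice in succession without leaving $T$. We show that an incoming
particle is then at most $K$ times as likely to attach in $B$ as in $T$,
whatever the current aggregate is. Thus the occupation probabilities
$a(x)=\PP(x\in A_\infty\mid G)$ satisfy
\[
 \sum_{x\in B}a(x)\le K\sum_{x\in T}a(x).
\]
These inequalities are all that we use about \DLA{}.

To find collars, we peel the map along a walk started inside it. The peeling
process forgets its initial boundary within a bounded number of scales, however
the peeled edges are chosen. The part of the walk after a first separation
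therefore produces a second one. This needs no embedding, invariance principle
or resistance estimate.

Whether $T$ screens does not depend on the map inside $B$, whose volume has a
heavy tail. So at each scale, with probability bounded below, a screened region
is far larger than $K$ times its collar. The aggregate must be unusually sparse
in such a region. We turn this into the loss of a fixed fraction of the density
per scale, through a recursion for the largest total mass that the inequalities
allow in a Boltzmann quadrangulation.

\section{Sparse Filling of a Boltzmann Map: Proof of Theorem~\ref{thm:disk}}
\label{sec:disk}

We first set up notation and state the four lemmas. The positive constants $c,C$
may change from line to line. Write $a(V)\coloneqq\sum_{x\in V}a(x)$, and write
$S[0,t]$ and $S(s,t]$ for the sets visited during the indicated times.

\subsection{Screens}

A pair $(T,B)$ of disjoint finite vertex sets is a \emph{$K$-screen} if, for
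some $x\in T$, the following has $\PP_x$-probability at least $1/K$. There are
times $t_1<t_2$ such that $S[0,t_2]\subset T$ and each of $S[0,t_1]$ and
$S(t_1,t_2]$ meets every path from $B$ to the complement of $T\cup B$.

\begin{lemma}\label{lem:screen}
Run \DLA{} on a fixed recurrent graph admitting \eqref{eq:harm}, and let $a(x)$
be the probability that $x\in A_\infty$. If $(T,B)$ is a $K$-screen and the seed
is not in $T\cup B$, then $a(B)\le Ka(T)$.
\end{lemma}

The value of $K$ will be fixed in Lemma~\ref{lem:exist}. For a finite vertex set
$V$, call $a\colon V\to[0,1]$ \emph{admissible} if $a(B)\le Ka(T)$ for every
$K$-screen with $T\cup B\subset V$. Define
\begin{equation}\label{eq:M}
 M(V)\coloneqq\max\{a(V)\mid a\text{ is admissible on }V\}.
\end{equation}
This number depends only on the graph induced on $V$ and the degrees of its
vertices. Restrictions of admissible functions are admissible, so $M$ is
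subadditive. Also $M(V)\le|V|$. By Lemma~\ref{lem:screen}, $M(V)$ bounds the
mean number of particles in any set $V$ that avoids the seed. We put
\[
 M(\q)\coloneqq M(V(\q)),\qquad m_p\coloneqq\EE^{(p)}M(\q).
\]

\subsection{Peeling}

We recall standard facts from \cite{Bud16,Cur23}. The total weight $W_p$ of
finite quadrangulations with half-perimeter $p$ and their mean size
$v_p\coloneqq\EE^{(p)}|\q|$ are
\[
 W_p=\frac{2^{p+1}(2p)!}{p!\,(p+2)!}\asymp8^p(p+1)^{-5/2},
 \qquad v_p=\frac{p(p+1)}2.
\]
Euler's formula gives $m_p\le v_p+p+1\le3v_p$ for $p\ge1$. Set
\[
 U_p\coloneqq p\,2^p\binom{2p}p\asymp8^p\sqrt p,\qquad
 w_p\coloneqq\frac{U_p}{W_p}=\frac{p(p+1)(p+2)}2 .
\]
A \emph{cylinder} $\cc$ of type $(p,\ell)$ is a finite planar map with a root
face of degree $2p$, a second rooted face of degree $2\ell$, and $|\cc|$ further
faces of degree four. Tutte's formula \cite{Tut62,CF12} states that for
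$p,\ell\ge1$ and $0\le z\le1$,
\begin{equation}\label{eq:cyl}
 \sum_{\cc}(z/12)^{|\cc|}
 =\frac{U_pU_\ell}{p+\ell}\,\bigl(1+\sqrt{1-z}\bigr)^{-p-\ell}.
\end{equation}
The \emph{Boltzmann cylinder} has law proportional to $12^{-|\cc|}$. Taking
$z=1-1/N$ in \eqref{eq:cyl} shows that it satisfies
\begin{equation}\label{eq:cylvol}
 \PP(|\cc|\ge N)\le C(p+\ell)/\sqrt N .
\end{equation}
Let $\PP_\infty^{(p)}$ be the law of the uniform infinite quadrangulation with
half-perimeter $p$. This map has one end. The \UIPQ{} has law
$\PP_\infty^{(2)}$, and opening its root edge into a face of degree two gives
$\PP_\infty^{(1)}$.

A \emph{peeling step} deletes an edge bordering the root face. Either a cell
merges with the root face and $p$ becomes $p+1$, or the edge is a bridge and the
map falls into two components whose half-perimeters sum to $p-1$. A \emph{piece}
$\uu$ of $\q$ is a map obtained by finitely many steps, keeping one component
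each time. Its \emph{boundary} is that of its root face. The corresponding
\emph{explored map} $\e$ consists of the faces of $\q$ that are not cells of
$\uu$, glued along the edges not in $\uu$. It has $|\e|$ cells and one hole, and
gluing $\uu$ into the hole gives back $\q$. We then write $\e\subset\q$.

If the hole has half-perimeter $p\ge1$, the spatial Markov property says that
\begin{equation}\label{eq:markov}
 \PP^{(\ell)}(\e\subset\q)=12^{-|\e|}\frac{W_p}{W_\ell},\qquad
 \PP_\infty^{(\ell)}(\e\subset\q)=12^{-|\e|}\frac{U_p}{U_\ell},
\end{equation}
and that, given this event, $\uu$ has law $\PP^{(p)}$ or $\PP_\infty^{(p)}$,
respectively. Likewise, in a Boltzmann cylinder of type $(k,\ell)$, the
probability of finding an explored map $\e$ with a hole of half-perimeter $k'$
that contains the second face is, by \eqref{eq:cyl},
\begin{equation}\label{eq:ratio}
 \frac{k+\ell}{k'+\ell}\;\PP_\infty^{(k)}(\e\subset\q).
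\end{equation}

In an infinite map we always keep the infinite component, and we reveal and
\emph{discard} the finite one. An \emph{algorithm} chooses each edge using only
what has been revealed and independent randomness. It produces pieces $\uu_n$,
explored maps $\e_n$ and half-perimeters $P_n$. For $0\le k\le p-2$, a step from
$P_n=p$ discards a map with half-perimeter $k$ with probability
\begin{equation}\label{eq:jump}
 \frac{2W_kU_{p-1-k}}{U_p}\asymp(k+1)^{-5/2}\sqrt{\frac{p-1-k}{p}},
\end{equation}
and that map has law $\PP^{(k)}$. Let $\tau_L\coloneqq\min\{n\mid P_n=L\}$.
Upward steps of $P_n$ have size one, so no level is skipped.

\begin{lemma}\label{lem:peel}
Under $\PP_\infty^{(\ell)}$, for any algorithm, $1/(P_n+1)$ is a
supermartingale. If $L\ge\ell$ and $F\ge0$ is a function of finite
quadrangulations that vanishes on the single vertex, then
\begin{equation}\label{eq:sum}
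 \EE_\infty^{(\ell)}\Bigl[\tau_L+
 \sum_{\vv\text{ discarded by step }\tau_L}F(\vv)\Bigr]
 \le CL^{3/2}\Bigl(1+\sum_{k=1}^Lk^{-5/2}\,\EE^{(k)}F\Bigr).
\end{equation}
In particular, $\EE_\infty^{(\ell)}|\e_{\tau_L}|\le CL^2$.
\end{lemma}

From now on, distances involving pieces are measured in the quadrangulation
itself, in both cases.

\begin{lemma}\label{lem:renew}
For all $\varepsilon>0$ and $D\ge0$ there is an integer $\Lambda\ge2$ such that
the following holds for all large $p$, uniformly over algorithms. With
$\PP_\infty^{(p)}$-probability at least $1-\varepsilon$, we have
$|\e_{\tau_{\Lambda p}}|>Dp^2$ and the piece $\uu_{\tau_{\Lambda p}}$ is at
distance at least $\sqrt p$ from the boundary of $\q$.
\end{lemma}

Consider an explored map $\e\subset\q$ with piece $\uu$. Call a vertex of
$G(\q)$ \emph{exposed} if it is a vertex of $\uu$ (primal case) or a face with a
side in $\uu$ (dual case). A finite walk $S_0,\dots,S_{t_2}$ is a \emph{double
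cut of $\e$} if it visits only unexposed sites and, for some $t_1<t_2$, each of
$S[0,t_1]$ and $S(t_1,t_2]$ meets every path from an external vertex to an
exposed one. Let
\[
 s(\e)\coloneqq\max_x\PP_x(\text{some initial segment of $S$ is a double cut
 of }\e).
\]
This quantity is determined by $\e$, whatever fills the hole. It can only
increase as the exploration continues. If $\q$ is finite and $s(\e)\ge1/K$, then
$\bigl(V(\q)\setminus V(\uu),V(\uu)\bigr)$ is a $K$-screen.

The \emph{standard algorithm} always deletes the root edge, and roots the
resulting maps by a fixed local rule.

\begin{lemma}\label{lem:exist}
There are $K<\infty$, $c_1\in(0,1)$ and an integer $\Lambda_1$ such that, for
the standard algorithm and all large $\ell$,
\[
 \PP_\infty^{(\ell)}\bigl(s(\e_{\tau_{\Lambda_1\ell}})\ge1/K\bigr)\ge c_1 .
\]
\end{lemma}

\subsection{The recursion}

\begin{proof}[Proof of Theorem~\ref{thm:disk}]
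By Lemma~\ref{lem:screen} it suffices to show that, for some
$\alpha\in(0,1/4]$,
\begin{equation}\label{eq:main}
 m_p\le Cp^{2-\alpha}.
\end{equation}
Let $\ell$ be large and sample $\q$ from $\PP^{(\ell)}$. Apply the standard
algorithm, now continuing in both components after each bridge. This gives a
tree of pieces. Write $p(\uu)$ and $\e(\uu)$ for the half-perimeter and explored
map of a piece. Comparing the two formulas in \eqref{eq:markov} gives, for
$\Phi\ge0$,
\begin{equation}\label{eq:many}
 \EE^{(\ell)}\sum_{\uu\colon p(\uu)\ge1}\Phi(\e(\uu))
 =\EE_\infty^{(\ell)}\sum_{n\ge0}\frac{w_\ell}{w_{P_n}}\,\Phi(\e_n).
\end{equation}

Put $\delta\coloneqq c_1/4$ and $L\coloneqq\Lambda\ell$, where the integer
$\Lambda>\Lambda_1$ is chosen below. \emph{Freeze} a piece as soon as its
half-perimeter is less than $\delta\ell$ (a \emph{small} piece) or equal to $L$
(a \emph{large} piece). Let $Z$ be the number of steps needed to freeze
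everything. By \eqref{eq:many} and \eqref{eq:sum},
\begin{equation}\label{eq:Z}
 \EE Z\le\delta^{-3}\,\EE_\infty^{(\ell)}\tau_L\le C_\Lambda\ell^{3/2}.
\end{equation}

Each large piece $\uu$ has a first ancestor $\uu'$ with half-perimeter
$\Lambda_1\ell$. Put $T_\uu\coloneqq V(\q)\setminus V(\uu')$, and call $\uu$
\emph{screened} if $s(\e(\uu'))\ge1/K$. In that case every admissible $a$
satisfies $a(V(\uu))\le a(V(\uu'))\le Ka(T_\uu)$. One step removes at most two
sites from the union of the sites of the current pieces. Therefore
\begin{equation}\label{eq:split}
 M(\q)\le2Z+\sum_{\uu\text{ frozen, not screened}}M(\uu)
 +K\sum_{\uu\text{ large}}M(T_\uu).
\end{equation}

We take expectations term by term. Under $\PP_\infty^{(\ell)}$, the
supermartingale in Lemma~\ref{lem:peel} shows that $P_n$ ever falls below
$\delta\ell$ with probability at most $(\delta\ell+1)/(\ell+1)\le c_1/2$. By
Lemma~\ref{lem:exist} and \eqref{eq:many}, the mean number of screened pieces is
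thus at least $(c_1/2)w_\ell/w_L$. Being frozen and being screened are
determined by $\e(\uu)$. So the Markov property lets us replace $M(\uu)$ by
$m_{p(\uu)}$ in the expectation of the first sum in \eqref{eq:split}.

Next, $M(T_\uu)$ is at most twice the number of steps leading to $\uu'$, plus
the sum of $M$ over the components that split off along the way. By
\eqref{eq:many} and \eqref{eq:sum}, the last term of \eqref{eq:split} has mean
at most
\[
 \frac{w_\ell}{w_L}\,C_0\ell^{3/2}
 \Bigl(1+\sum_{k=1}^{\Lambda_1\ell}k^{-5/2}m_k\Bigr),
\]
where $C_0$ does not depend on $\Lambda$. Consequently, if $f(0)=0$ and
$m_p\le f(p)$ for all $p\ge1$, then
\begin{equation}\label{eq:rec}
 m_\ell\le C_\Lambda\ell^{3/2}+\mathcal Lf(\ell),
\end{equation}
where $\mathcal L$ is the linear operator
\begin{equation}\label{eq:L}
 \mathcal Lf(\ell)\coloneqq\EE\sum_{\uu\text{ frozen}}f(p(\uu))
 -\frac{w_\ell}{w_L}\Bigl(\frac{c_1}2f(L)
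 -C_0\ell^{3/2}\sum_{k=1}^{\Lambda_1\ell}k^{-5/2}f(k)\Bigr).
\end{equation}

We test $\mathcal L$ on $f_\beta(p)\coloneqq v_pp^{-\beta}$, with $f_\beta(0)=0$
and $0\le\beta\le1/4$. The expression in parentheses in \eqref{eq:L} is at least
$(c_1\Lambda^{7/4}/4-C)\ell^{2-\beta}$, with $C$ independent of $\Lambda$ and
$\beta$. Fix $\Lambda$ so that this is at least
$\ell^{2-\beta}\ge f_\beta(\ell)$. Put $\kappa\coloneqq\Lambda^{-3}/2$. Since
$w_\ell/w_L\ge\Lambda^{-3}$, the term subtracted in \eqref{eq:L} is at least
$2\kappa f_\beta(\ell)$.

The frozen pieces have disjoint sets of cells, so
$\EE\sum_{\uu\text{ frozen}}v_{p(\uu)}\le v_\ell$. Let $0<\eta<\delta/4$. A
frozen piece with half-perimeter $1\le k<\eta\ell$ has a parent with
half-perimeter $p\ge4k$. One step from such a parent creates it with probability
$2W_kW_{p-1-k}/W_p\le Ck^{-5/2}$. Using \eqref{eq:Z}, we get
\begin{align*}
 \ell^\beta\,\EE\sum_{\uu\text{ frozen}}f_\beta(p(\uu))
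 &\le\eta^{-\beta}v_\ell
 +C_\Lambda\ell^{3/2}\sum_{1\le k<\eta\ell}k^{-1/2}(\ell/k)^{1/4}\\
 &\le\bigl(\eta^{-\beta}+C_\Lambda\eta^{1/4}\bigr)v_\ell .
\end{align*}
Choose first $\eta$ and then $\alpha\in(0,1/4]$ so that the last factor in
parentheses is at most $1+\kappa$ for $\beta\le\alpha$. We have shown that, for
some $\ell_0$,
\begin{equation}\label{eq:contract}
 \mathcal Lf_\beta(\ell)\le(1-\kappa)f_\beta(\ell),
 \qquad\beta\in\{0,\alpha\},\quad\ell\ge\ell_0 .
\end{equation}

For $\varepsilon>0$, let $\theta$ be the smallest constant such that
$m_p\le\theta(f_\alpha(p)+\varepsilon f_0(p))$ for all $p\ge1$. It is finite
because $m_p\le3v_p$. Apply \eqref{eq:rec} and \eqref{eq:contract} to
$f=\theta(f_\alpha+\varepsilon f_0)$, and use $\ell^{3/2}\le2f_\alpha(\ell)$.
This gives
\[
 \theta\le\max\{3\ell_0,\ 2C_\Lambda+(1-\kappa)\theta\}.
\]
Hence $\theta$ is bounded independently of $\varepsilon$. Letting
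$\varepsilon\downarrow0$ proves \eqref{eq:main}.
\end{proof}

\section{Proofs of the screening and peeling lemmas}\label{sec:lemmas}

\begin{proof}[Proof of Lemma~\ref{lem:screen}]
Let $A$ be a finite connected set containing the seed, and let
$z\notin A\cup T\cup B$. We show that
\begin{equation}\label{eq:onestep}
 \PP_z(Y\in B)\le K\,\PP_z(Y\in T).
\end{equation}
We may assume that some $b\in B\setminus A$ is adjacent to $A$. Then
$A\cup\{b\}$ contains a path from $b$ to the seed. So on the event defining the
screen, $S(t_1,t_2]$ meets $A$.

For $y\notin A$ put $\phi(y)\coloneqq\PP_y(Y\in T)$. We claim that every finite
path $\pi$ from $z$ to $B$ that avoids $A$ contains a vertex with $\phi\ge1/K$.
To see this, start the walk at the point $x$ in the definition of the screen.
With probability at least $1/K$, it meets $\pi$ by time $t_1$ and later meets
$A$, all without leaving $T$. On this event, the walk restarted at its first
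visit to $\pi$ attaches in $T$, under either rule. The strong Markov property
gives $1/K\le\max_\pi\phi$, as claimed.

Now start the walk at $z$. If $Y\in B$, its path up to the attached vertex is
such a path $\pi$. Hence it reaches $\{\phi\ge1/K\}$ no later than it attaches.
Applying the strong Markov property at the hitting time of this set proves
\eqref{eq:onestep}.

Letting $z\to\infty$ gives $\mu_A(B)\le K\mu_A(T)$. The lemma follows, because
$a(V)=\sum_{n\ge1}\EE\mu_{A_n}(V)$ for every set $V$ that avoids the seed.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:peel}]
Given $P_n=p$, let $R\coloneqq(p+1)/(P_{n+1}+1)$. Summing \eqref{eq:ratio} over
the outcomes of one step, for a cylinder of type $(p,1)$, gives $\EE R\le1$.
This is the supermartingale property.

With probability at least $cp^{-3/2}$ we have $|\sqrt R-1|\ge c$. For large $p$
this follows from \eqref{eq:jump} with $p/4\le k\le p/2$, and for bounded $p$
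from the upward step. Since $2\sqrt R=1+R-(\sqrt R-1)^2$, we get
$\EE\sqrt R\le1-cp^{-3/2}$. Thus $(P_n+1)^{-1/2}$ has drift at most
$-cP_n^{-2}$, and
\[
 \EE_\infty^{(p)}\sum_{n\ge0}P_n^{-2}\le Cp^{-1/2}.
\]
As $P_n<2p$ before $\tau_{2p}$, it follows that
$\EE_\infty^{(p)}\tau_{2p}\le Cp^{3/2}$. Summing over dyadic scales gives
$\EE_\infty^{(\ell)}\tau_L\le CL^{3/2}$.

By \eqref{eq:jump}, each step up to $\tau_L$ adds at most
$C\sum_{k=1}^Lk^{-5/2}\EE^{(k)}F$ to the sum in \eqref{eq:sum}, in conditional
mean. This proves \eqref{eq:sum}. The last assertion is the case
$F(\vv)=|\vv|$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:renew}]
We use \cite[Theorem~1 and Propositions~1 and~2]{CM20} in the following form.
For every $\varepsilon'>0$ there is $H$ such that, for every algorithm and all
large $n$, with $\PP_\infty^{(1)}$-probability at least $1-\varepsilon'$,
\begin{equation}\label{eq:CM}
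\begin{gathered}
 H^{-1}\le P_n/n^{2/3}\le H,\qquad H^{-1}\le|\e_n|/n^{4/3}\le H,\\
 \text{$\e_n$ lies within distance $Hn^{1/3}$ of the root vertex,}\\
 \text{$\uu_n$ is at distance at least $n^{1/3}/H$ from the root vertex.}
\end{gathered}
\end{equation}
(In \cite{CM20} volume means the number of inner vertices, which differs from
$|\e_n|$ by $O(P_n)$.)

Fix an algorithm under $\PP_\infty^{(1)}$ and let $p$ be large. We choose three
constants, independent of the algorithm, so that each of the following fails
with probability at most $\varepsilon/3$.
\begin{enumerate}
\item The map $\e_{\tau_p}$ has at most $D_1p^2$ cells and lies within distance
$D_1\sqrt p$ of the root. Such a $D_1$ exists by $\EE\tau_p\le Cp^{3/2}$ and
\eqref{eq:CM}.
\item At step $n=\lceil D_2p^{3/2}\rceil$, we have $|\e_n|>(D+D_1)p^2$, and
$\uu_n$ is at distance at least $(D_1+1)\sqrt p$ from the root. Such a $D_2$
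exists by \eqref{eq:CM}.
\item We have $\tau_{\Lambda p}>n$. Indeed, after reaching a level $L\ge2$, the
half-perimeter stays above $L/4$ with probability at least $1/2$, by
Lemma~\ref{lem:peel}. So $\PP(\tau_L\le n)\le2\PP(P_n>L/4)$, and \eqref{eq:CM}
provides $\Lambda$.
\end{enumerate}
The piece $\uu_{\tau_p}$ has law $\PP_\infty^{(p)}$. On these three events, its
exploration between $\tau_p$ and $\tau_{\Lambda p}$ satisfies the conclusion of
the lemma.

It remains to check that the threshold for $p$ is uniform over algorithms.
Otherwise there are $p_i$, with $p_{i+1}>\Lambda p_i$, and algorithms that
violate the conclusion at $p_i$. The single algorithm that uses the $i$th of
these between $\tau_{p_i}$ and $\tau_{\Lambda p_i}$ contradicts what we have
just proved.
\end{proof}

\section{Existence of Screens: Proof of Lemma~\ref{lem:exist}}\label{sec:exist}

We begin by describing peeling along a walk. Mark a side of a face, and regard
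this face as the root face. The walk starts at the marked face in the dual case,
and at the initial vertex of the marked side in the primal case. At time $t$ we
delete the following edges, if they lie in an unrevealed piece.
\begin{itemize}
\item In the dual case, we delete the edge crossed on the way to $S_t$.
\item In the primal case, we delete the edges at $S_t$ one at a time, turning
around $S_t$ from the root face of its piece.
\end{itemize}
These are peeling steps, and they reveal all that is needed to sample the next
move of the walk.

For a piece $\vv$, let $\langle\vv\rangle$ be its set of vertices in the primal
case, and its set of faces other than its root face in the dual case. At any
moment of the exploration at time $t$,
\begin{equation}\label{eq:cut}
 \text{every edge of the walk's graph that leaves $\langle\vv\rangle$ has an
 endpoint in $S[0,t]$.}
\end{equation}
In the primal case this holds because such an edge has been deleted. In the dual
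case, no side of an unvisited face has been deleted, so an unvisited face with a
side in $\vv$ belongs to $\langle\vv\rangle$. Note also that $S[0,t]$ contains
no vertex of $\vv$ off its boundary (primal case) and no face in
$\langle\vv\rangle$ (dual case).

Now sample $\q$ from $\PP_\infty^{(\ell)}$ and call its root face $\partial$.
Mark a side of a cell according to counting measure, and run the walk from this
mark. Let $\NN$ be the resulting infinite measure on map, mark and walk. We
reserve $\uu_n$ and $\e_n$ for the standard exploration of $\q$ from $\partial$.
Let $n_*$ be the last $n$ with $|\e_n|\le D\ell^2$. In Steps~1--3 we find $D$
such that, for large $\ell$,
\begin{equation}\label{eq:goal}
 \NN(\text{an initial segment of $S$ is a double cut of }\e_{n_*})\ge c\ell^2 .
\end{equation}

\medskip
\noindent\emph{Step 1: the first cut.}
Peel along the walk from the mark. A \emph{split configuration} $\g$ is a record
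of this exploration and of the walk, up to and including the deletion of a
bridge. The two components created by this last deletion are left unrevealed,
and one of them is designated as finite. Let $k$ be its half-perimeter and $p$
that of the other. Let $|\g|$ count the revealed faces other than the marked
one, and let $t_1$ be the current time of the walk. Let $\nu(\g)$ be
$12^{-|\g|}$ times the probability of the recorded moves.

In the \UIPQ{} marked at its root, $\g$ occurs with probability
\[
 \rho(\g)\coloneqq\nu(\g)\,W_kU_p/U_2 .
\]
For an integer $D_1$, let $\Gamma$ be the set of configurations with
$k,p\in[\ell,D_1\ell]$ and $|\g|\le D_1\ell^2$. We claim that, for suitable
$D_1$,
\begin{equation}\label{eq:Gamma}
 \sum_{\g\in\Gamma}\rho(\g)\ge c .
\end{equation}
The first peeling step under $\PP_\infty^{(1)}$ always leads to half-perimeter
$2$, so the first line of \eqref{eq:CM} also holds under $\PP_\infty^{(2)}$.
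Take it with $\varepsilon'=1/2$, and let
$N\coloneqq\lceil(5H\ell)^{3/2}\rceil$. For each $n\in[N,2N]$, with probability
at least $1/2$, the half-perimeter after $n$ steps lies in $[5\ell,C\ell]$ and
at most $C\ell^2$ cells have been revealed. By \eqref{eq:jump}, the next step
then cuts off a half-perimeter $k\in[\ell,2\ell]$ with probability at least
$c\ell^{-3/2}$. Summing over $n$ proves \eqref{eq:Gamma}.

Under $\NN$, let $E_\g$ be the event that the exploration from the mark produces
$\g$, with $\partial$ a face of the finite component. That component is then a
cylinder $\cc$ of type $(k,\ell)$. Gluing $\cc$ into $\g$ gives an explored map
rooted at $\partial$. It has a marked side, $|\g|+|\cc|+1$ cells and a hole of
half-perimeter $p$. Distinct cylinders give disjoint events. By
\eqref{eq:markov}, \eqref{eq:cyl} and $U_2=48$,
\begin{equation}\label{eq:mecke}
 \NN(E_\g)=\frac{\nu(\g)}{12}\cdot\frac{U_kU_\ell}{k+\ell}\cdot
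 \frac{U_p}{U_\ell}=\frac{4w_k}{k+\ell}\,\rho(\g).
\end{equation}
Given $E_\g$, the two components are independent. One is a Boltzmann cylinder of
type $(k,\ell)$ and the other has law $\PP_\infty^{(p)}$.

The events $E_\g$ are disjoint, because only one deletion separates $\partial$
from infinity. By \eqref{eq:Gamma} and \eqref{eq:mecke},
\begin{equation}\label{eq:first}
 \NN\Bigl(\bigcup_{\g\in\Gamma}E_\g\Bigr)\ge c\ell^2 .
\end{equation}
In Steps 2 and 3 we condition on $E_\g$ for a fixed $\g\in\Gamma$.

\medskip
\noindent\emph{Step 2: the second cut.}
Continue peeling along the walk in both pieces. In the cylinder, keep the
component containing $\partial$ and discard the other. Declare failure, and stop
the walk, if a side of $\partial$ is deleted. Take $\Lambda$ from
Lemma~\ref{lem:renew} with $\varepsilon=1/8$, and put
$L\coloneqq\Lambda D_1\ell$. Let $t_2$ be the time of the walk at which one of
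the two half-perimeters first reaches $L$. Complete the deletions of that time
and stop. We call the outcome a \emph{success} if
\begin{enumerate}
\item[(i)] there was no failure;
\item[(ii)] one of the two current pieces is at distance at least $2$ from the
boundary that it had in $\g$;
\item[(iii)] neither half-perimeter has reached $\Lambda L$.
\end{enumerate}
Success is determined by the record of the exploration.

To bound its probability, first replace the cylinder by an independent map with
law $\PP_\infty^{(k)}$. There is then no failure, and $t_2<\infty$ because the
walk leaves every finite set. Each piece is explored by an algorithm, with the
other piece and the moves of the walk as independent randomness. Extend both
algorithms arbitrarily after $t_2$. Apply Lemma~\ref{lem:renew} to each of them
twice, from its initial half-perimeter and from $\tau_L$. With probability at
least $1/2$, all four conclusions hold.

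In that case (ii) holds for a piece that reached $L$. Condition (iii) is
immediate in the dual case. In the primal case, suppose that the deletions at
$S_{t_2}$ carried a half-perimeter from $L$ to $\Lambda L$. Then $S_{t_2}$ would
be on the boundary of that piece at step $\tau_L$ and still in the piece at step
$\tau_{\Lambda L}$, which we have excluded.

Now return to the cylinder. By \eqref{eq:ratio}, the probability of each
successful record is multiplied by $(k+\ell)/(k'+\ell)$, where $k'<\Lambda L$ is
the final half-perimeter on the cylinder side. Hence
\begin{equation}\label{eq:second}
 \NN(\text{success}\mid E_\g)\ge c_2\coloneqq\frac1{2\Lambda^2D_1}.
\end{equation}

On success, let $\vv$ be the infinite piece at time $t_2$. By (i), the walk has
visited no external vertex of $G(\q)$. It has also visited no site of $\vv$.
Consider a path from an external vertex to a site of $\vv$. It passes from the
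cylinder piece to the infinite piece, both in $\g$ and at time $t_2$. By
\eqref{eq:cut} applied to $\g$, it meets $S[0,t_1]$. By \eqref{eq:cut} applied
to the piece in (ii), it also contains a point of $S[0,t_2]$ that is an endpoint
of an edge leaving that piece. By (ii), this point was in the interior of the
corresponding piece of $\g$, so it is not in $S[0,t_1]$. Thus
\begin{equation}\label{eq:double}
\begin{gathered}
 \text{each of $S[0,t_1]$ and $S(t_1,t_2]$ meets every path}\\
 \text{from an external vertex to $V(\vv)$.}
\end{gathered}
\end{equation}

\medskip
\noindent\emph{Step 3: comparison with the standard exploration.}
Reveal the whole cylinder and run the standard algorithm from $\partial$.
Whenever it deletes an edge of what remains of $\vv$, delete that edge there too
and keep the infinite component. Call the result $\vv_n$.

By induction $\vv_n\subset\uu_n$, and the root faces of both contain $\partial$.
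So each edge deleted from $\vv_n$ borders its root face, and its choice uses
only information from outside $\vv_n$. The procedure never stalls, because only
finitely many edges lie outside $\vv_n$. It therefore continues the algorithm
that has been exploring the infinite component of $\g$. (If there was no
success, continue that algorithm arbitrarily.)

Take $\Lambda'$ from Lemma~\ref{lem:renew} with $\varepsilon=c_2/4$, and stop at
the first $n$ for which $\vv_n$ has half-perimeter $\Lambda'\Lambda L$. By
(iii), the level $\Lambda L$ is reached only after time $t_2$. Apply the lemma
from that level. Outside an event of probability at most $c_2/4$, success then
implies that $\vv_n$ is at distance at least $2$ from the boundary of $\vv$. In
this case no edge outside $\vv$ touches $\vv_n$. So $\vv_n$ is a whole component
of $\q$ minus the first $n$ edges deleted by the standard algorithm, which means
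that $\vv_n=\uu_n$. Moreover, every exposed vertex of $\e_n$ is a site of $\vv$.
By \eqref{eq:double}, the walk $S_0,\dots,S_{t_2}$ is a double cut of $\e_n$.

The cells of $\e_n$ are the marked cell, those of $\g$, those of the cylinder,
and those removed from the infinite component of $\g$ by the time it reaches
half-perimeter $\Lambda'\Lambda L$. By \eqref{eq:cylvol} and
Lemma~\ref{lem:peel}, there is $D$ such that these number more than $D\ell^2$
with probability at most $c_2/4$. Thus, by \eqref{eq:second}, with conditional
probability at least $c_2/2$ we have a double cut of $\e_n$ with $n\le n_*$. It
is then also a double cut of $\e_{n_*}$. Together with \eqref{eq:first}, this
proves \eqref{eq:goal}.

\medskip
\noindent\emph{Step 4: removing the mark.}
A mark that contributes to \eqref{eq:goal} is a side of a cell of $\e_{n_*}$,
and there are at most $4D\ell^2$ of these. Hence
$\EE_\infty^{(\ell)}s(\e_{n_*})\ge4c_1$ for some $c_1>0$. Since $s\le1$,
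\[
 \PP_\infty^{(\ell)}\bigl(s(\e_{n_*})\ge2c_1\bigr)\ge2c_1 .
\]
Lemma~\ref{lem:renew} provides $\Lambda_1$ such that
$\tau_{\Lambda_1\ell}>n_*$ with probability at least $1-c_1$. As $s(\e_n)$ is
nondecreasing, Lemma~\ref{lem:exist} follows with $K\coloneqq1/(2c_1)$. \qed

\section{Mass and Radius: Proof of Theorem~\ref{thm:mass} and
Corollary~\ref{cor:radius}}\label{sec:mass}

\begin{proof}[Proof of Theorem~\ref{thm:mass}]
We have $G=G(\q)$, where $\q$ has law $\PP_\infty^{(2)}$. The seed is one of at
most four external vertices. Explore $\q$ with the standard algorithm. By
Lemma~\ref{lem:screen},
\[
 \EE\bigl[\,|A_\infty\setminus V(\uu_{\tau_L})|\bigm|\q\bigr]
 \le4+2\tau_L+\sum_{\vv\text{ discarded by step }\tau_L}M(\vv).
\]
With $\alpha\le1/4$ as in \eqref{eq:main}, the bound \eqref{eq:sum} gives
\begin{equation}\label{eq:hull}
 \EE\,|A_\infty\setminus V(\uu_{\tau_L})|\le CL^{2-\alpha}.
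\end{equation}

Take $\Lambda$ from Lemma~\ref{lem:renew} with $\varepsilon=1/2$. For a large
integer $r$, put
\[
 p_j\coloneqq4r^2\Lambda^j,\qquad
 J\coloneqq\bigl\lfloor\tfrac\alpha4\log_\Lambda r\bigr\rfloor .
\]
Given the exploration up to $\tau_{p_j}$, with probability at least $1/2$ the
piece $\uu_{\tau_{p_{j+1}}}$ is at distance at least $2r$ from the boundary of
$\uu_{\tau_{p_j}}$, and hence from the boundary of $\q$. This happens for some
$j<J$ with probability at least $1-2^{-J}$.

Every element of $\BB_r$ is a vertex within distance $r$ of the boundary of
$\q$, or a face incident to such a vertex. So on the above event $\BB_r$ is
disjoint from $V(\uu_{\tau_{p_J}})$. Since
$p_J^{2-\alpha}\le Cr^{4-3\alpha/2}$, Markov's inequality and \eqref{eq:hull}
give
\[
 \PP\bigl(|A_\infty\cap\BB_r|>r^{4-\alpha}\bigr)
 \le2^{-J}+Cr^{-\alpha/2}\le Cr^{-c}.
\]
Apply Borel--Cantelli along powers of two and use monotonicity in $r$. Almost
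surely $|A_\infty\cap\BB_r|\le16r^{4-\alpha}$ for all large $r$. Decreasing
$\alpha$ absorbs the factor $16$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:radius}]
Let $\alpha$ be as in Theorem~\ref{thm:mass}, and put $\beta\coloneqq\alpha/20$
and $r\coloneqq n^{1/4+\beta}$. Almost surely, for all large $n$,
\[
 |A_n\cap\BB_r|\le n^{(1/4+\beta)(4-\alpha)}\le n^{1-\beta}.\qedhere
\]
\end{proof}

\end{document}
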